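# The hexagonal lattice maximizes planar Riesz polarization for $s\ge 16$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the hexagonal lattice maximizes the minimum of the Riesz potential $\sum_x|y-x|^{-s}$ among *all* planar configurations of given density, for every $s\ge16$. In this range this proves the conjecture of Borodachov, Hardin, Reznikov and Saff on the constant $\sigma_{s,2}$. We also prove a stability inequality. It gives uniqueness among periodic configurations and shows that optimal configurations on closed surfaces are asymptotically hexagonal. The planar results also hold for the Gaussians $e^{-\pi\alpha r^2}$, $\alpha\ge7$, at density one. The proof needs no computer assistance.

## 1. Introduction

For a decreasing kernel $f$ and a locally finite multiset $X\subset\mathbb R^2$, put
$$U_X(y)=\sum_{x\in X}f(|y-x|),\qquad P_f(X)=\inf_{y\in\mathbb R^2}U_X(y).$$
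For compact $A\subset\mathbb R^n$, the maximal Riesz polarization is
$$\mathcal P_s(A,N)=\max_{x_1,\dots,x_N\in A}\ \min_{y\in A}\ \sum_i|y-x_i|^{-s}.$$
Its unconstrained version $\mathcal P_s^*(A,N)$ allows $x_i\in\mathbb R^n$.

Borodachov, Hardin, Reznikov and Saff [4, Theorem 2.2] proved that for $s>d$ there is a constant $\sigma_{s,d}$ such that
$$\mathcal P_s(A,N)\sim\sigma_{s,d}\,\bigl(N/\mathcal H_d(A)\bigr)^{s/d}\tag{1}$$
when $A$ is a $d$-cube or a closed $d$-dimensional $C^1$ submanifold. They also proved that asymptotically optimal configurations equidistribute with respect to the Hausdorff measure $\mathcal H_d$. Hardin, Petrache and Saff [7, Theorem 1.14] extended (1) to $\mathcal P_s^*$ and to compact strongly rectifiable sets; see also [1].

Let $\Lambda$ be the hexagonal lattice of covolume one. It was conjectured in [4, §2], and recalled in [7], that for $s>2$
$$\sigma_{s,2}=\frac{3^{s/2}-1}{2}\,\zeta_\Lambda(s),\qquad \zeta_\Lambda(s)=\sum_{v\in\Lambda\setminus\{0\}}|v|^{-s}.\tag{2}$$
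More generally, [7, §8.4] asks whether, for suitable kernels in low dimensions, a lattice is optimal among all infinite configurations.

**Previous results.**

- Hardin, Kendall and Saff [6] determined $\sigma_{s,1}$. To my knowledge, no value of $\sigma_{s,d}$ with $s>d\ge2$ was known.
- Reznikov, Saff and Volberg [10] showed that $\sigma_{s,2}^{2/s}\to3\sqrt3/2$ as $s\to\infty$. This limit corresponds to Kershner's covering theorem [8].
- Bétermin, Faulhuber and Steinerberger [3] proved that $\Lambda$ is optimal among *lattices*, for all completely monotone functions of squared distance. Faulhuber [5] proved that it also beats the honeycomb.
- The universal optimality of $\Lambda$ for *energy* was recently proved in [9]. The standard comparison between the two problems bounds polarization only from below, whereas (2) requires an upper bound.

**New results.** Write $Q_L=[-L/2,L/2]^2$.

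**Theorem 1.** *Let $f(r)=r^{-s}$ with $s\ge16$, or $f(r)=e^{-\pi\alpha r^2}$ with $\alpha\ge7$. Every multiset $X\subset\mathbb R^2$ with $\limsup_{L\to\infty}\#(X\cap Q_L)/L^2\le1$ satisfies*
$$P_f(X)\le P_f(\Lambda).$$
*If $X$ is periodic, equality holds only when $X$ is congruent to $\Lambda$.*

**Theorem 2.** *Let $s\ge16$.*

*(a) Formula (2) holds.*

*(b) Let $A\subset\mathbb R^n$ be a closed $C^1$ surface, and let $\omega_N\subset A$ be asymptotically optimal $N$-point configurations. Put $\ell_N=(2\mathcal H_2(A)/(\sqrt3N))^{1/2}$. For every $\epsilon>0$, all but $o(N)$ points $x\in\omega_N$ have both of the following properties:*

- *no other point of $\omega_N$ lies within $(1-\epsilon)\ell_N$ of $x$;*
- *some regular hexagon with center $x$ and side $\ell_N$ has a point of $\omega_N$ within $\epsilon\ell_N$ of each vertex.*

Thus the asymptotic formulas of [4, 7] become explicit in dimension two. For example, for $s\ge16$,
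$$\mathcal P_s(\mathbb S^2,N)\sim\mathcal P_s^*(\mathbb S^2,N)\sim\tfrac12(3^{s/2}-1)\,\zeta_\Lambda(s)\,(N/4\pi)^{s/2}.$$
The range $2<s<16$ of the conjecture is not settled here.

**Method.** In the classical Delaunay proof of Kershner's theorem, each triangle has circumradius at most 1, and hence area at most $3\sqrt3/4$. For polarization a triangle can be larger, because other points add to the potential at its circumcenter. We show that, in total, the area gained this way is at most the area lost through distortion of the triangles. Comparing with a reference lattice away from defects is an idea from Theil's work on energy minimization [11]. Our configurations may contain arbitrarily dense clusters. To handle them, we fix a point and sum over triangles, which are disjoint.

## 2. The main inequality

Tile the plane by equilateral triangles of circumradius 1, with one tile centered at the origin. Let $H$ be the vertex set. The tiles have side $\sqrt3$ and area $A_0=3\sqrt3/4=1.2990\ldots$

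Call a decreasing function $f:(0,\infty)\to(0,\infty)$ *admissible* if:

- **(A1)** $f(1)=1$, and $f(r)\le r^{-16}$ for $r\ge1$.
- **(A2)** For some $0<\mu\le1/8$, we have $(r^2-1+\mu)f(r)\le\mu$ for all $r>0$.
- **(A3)** On $[1.7,\infty)$, $f$ is $C^2$, $|f'(r)|\le16r^{-17}$ and $f''(r)\le272r^{-18}$.

The kernel $r^{-s}$ is admissible for $s\ge16$. Indeed, (A2) with $\mu=2/s$ is Bernoulli's inequality, and $sr^{-s}$ and $s(s+1)r^{-s}$ decrease in $s\ge16$ when $r\ge1.7$.

The kernel $e^{-\beta(r^2-1)}$ is admissible for $\beta\ge8$, with $\mu=1/\beta$. For (A3), use $|f'|=2\beta rf$ and $f''\le4\beta^2r^2f$. For $r\ge1.7$ both bounds decrease in $\beta$, and $f(r)\le r^{-20}$ at $\beta=8$.

Let $X$ be a set invariant under a lattice $\Gamma$, with $N$ points per period. Fix a $\Gamma$-invariant Delaunay triangulation. The open circumdisc $\Omega_T$ of each triangle $T$ contains no point of $X$, and every point is joined to its nearest neighbors. By the angle sum there are $2N$ triangles per period.

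Let $c_T$ and $R_T$ be the circumcenter and circumradius of $T$. Put
$$u_T=R_T^2,\qquad a_T=|T|/A_0,\qquad p_T=a_T/u_T,\qquad E_T=1-p_T+p_T(u_T-1)^2.$$
We have $p_T\le1$, with equality only for equilateral triangles. So $E_T\ge0$, with equality only when $T$ is congruent to a tile.

**Theorem 3.** *If $f$ is admissible and $U_X\ge U_H(0)$ everywhere, then*
$$2N-\frac{\operatorname{covol}\Gamma}{A_0}\ \ge\ \frac1{10}\sum_{T\bmod\Gamma}\min\Bigl(E_T,\frac1{50}\Bigr).\tag{3}$$

The left side equals $\sum_T(1-a_T)$. In the proof, all total sums and counts are taken modulo $\Gamma$. A sum over orbits of pairs can be grouped by either entry.

### 2.1 Good and bad triangles

Call $T$ *good* if $E_T\le0.02$ and $a_T\ge0.98$, and *bad* otherwise. Let $B$ be the number of bad triangles. A vertex is *bad* if it belongs to a bad triangle, and *good* otherwise.

Call $T$ *active* if it is good or $u_T>1$. Every active triangle has $u_T\ge0.98$. Put
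$$D_T=\begin{cases}E_T&T\text{ active},\\1-a_T&\text{otherwise},\end{cases}\qquad \bar a_T=\min(a_T,p_T)=\frac{a_T}{\max(1,u_T)}.$$
The identity $a_T-1+E_T=a_T(u_T-1)$ gives
$$\sum_T(a_T-1+D_T)=\sum_{T\text{ active}}a_T(u_T-1).\tag{4}$$
It also gives $1-a_T\ge E_T$ when $u_T\le1$. Treating the cases $u_T\le1$ and $u_T>1$ separately, we get
$$D_T>0.02\quad\text{and}\quad\bar a_T\ge1-D_T\qquad\text{for bad }T.\tag{5}$$
Good triangles have $\bar a_T\ge0.98$. A non-acute triangle has area at most $R_T^2$, so it has $p_T\le1/A_0<0.77$.

**Lemma 4.** *Let $2b$ be the length of a side of $T$, let $h$ be the corresponding altitude, and let $\theta$ be the opposite angle.*

*(a) If $A_0\bar a_T\ge t>1$, then $T$ is acute and $h^2-b^2\ge2t(t-1)$.*

*(b) If $T$ is good, it contains the disc of radius $0.36$ about $c_T$, and*
$$u_T\le\tfrac87,\quad h>1.37,\quad 2b>1.57,\quad h^2-b^2>1,\quad b^2<0.94,\quad \tfrac{2\pi}7<\theta<\tfrac{2\pi}5.$$
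*Moreover, $|u_T-1|$, $|\theta-\pi/3|$ and $|2b/\sqrt3-1|$ are at most $\varepsilon_T:=\sqrt{E_T/0.96}$.*

*Proof.* In a triangle with circumradius at most 1 and area $bh>1$, we have
$$1<bh\le h\le1+\sqrt{1-b^2}.$$
Hence $b^2\le h(2-h)$ and $h^2-b^2\ge2h(h-1)$. Apply this to $T/\max(1,R_T)$, whose area is $A_0\bar a_T$. This gives (a), where acuteness follows from $p_T>1/A_0$.

If the area is at least $0.98A_0>1.273$, the same inequalities give
$$h^3(2-h)>1.62,\qquad b\bigl(1+\sqrt{1-b^2}\bigr)>1.273.$$
The left sides increase for $h\le3/2$ and $b\le\sqrt3/2$, and the inequalities fail at $h=1.37$ and $b=0.785$. Thus $h>1.37$, $b>0.785$ and $h^2-b^2>1$.

For good $T$ this applies to $T/\max(1,R_T)$, so these three bounds hold for $T$. It also applies to $T/R_T$, and gives $\sin\theta>0.785$ and $\cos\theta>0.37$. The angle bounds follow. The distance from $c_T$ to the side is $R_T\cos\theta>0.36$. Also $(u_T-1)^2\le0.02/0.98=1/49$.

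Put $\delta=\theta-\pi/3$, so that $|\delta|<0.15$. Then
$$1-p_T\ge1-\frac{\sin\theta(1+\cos\theta)}{A_0}=\frac23(1-\cos\delta)\Bigl(2+\cos\delta-\frac{\sin\delta}{\sqrt3}\Bigr)\ge0.96\,\delta^2.$$
Therefore $\delta^2+(u_T-1)^2\le\varepsilon_T^2\le1/48$.

The function $2b/\sqrt3=2\sqrt{u/3}\sin\theta$ has gradient of norm less than 1 on $[0.98,8/7]\times[2\pi/7,2\pi/5]$. So it differs from 1 by at most $\varepsilon_T$. Finally, concavity of $\log$ and of $\log\sin$ gives
$$\log(4b^2/3)\le(u_T-1)+2\delta/\sqrt3\le\sqrt{7/3}\,\varepsilon_T\le\sqrt7/12,$$
and hence $b^2<0.94$. ∎

It follows that every vertex belongs to at most six good triangles. A good vertex has degree six, its star contains the disc of radius $1.37$ about it, and all other points of $X$ are more than $1.57$ away.

For any $c\in\mathbb R^2$, packing discs of radius $0.785$ in an annulus shows that at most $2t^2/0.785^2$ good vertices satisfy $1.57\le|x-c|\le t$. By (A1) and integration by parts,
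$$\sum_{x\text{ good},\ |x-c|\ge r}f(|x-c|)\le3.71\,r^{-14}\qquad(r\ge1.57).\tag{6}$$

### 2.2 Reduction to four estimates

A *pair* $(T,x)$ consists of an active triangle $T$ and a point $x\in X$ that is not a vertex of $T$. Define its *weight* by
$$w(T,x)=\lambda_Tf(|x-c_T|),\qquad \lambda_T=\tfrac13a_T(u_T-1+\mu)_+.$$
For good $T$ we have $\lambda_T\le\frac13\cdot\frac87(\frac17+\frac18)<0.103$.

Write $U_H(0)=3+\tau$, where $\tau>0$. By (A2), $(u-1+\mu)_+(1-f(\sqrt u))\ge u-1$ for all $u>0$. The hypothesis $U_X(c_T)\ge3+\tau$ therefore gives
$$a_T(u_T-1)\le3\lambda_T\bigl(1-f(R_T)\bigr)\le\sum_xw(T,x)-\tau\lambda_T.\tag{7}$$

For a Delaunay triangle $S$ with vertex $x$, let $C(S,x)$ be the open cone at $x$ spanned by $S$. Put $K(S,x)=C(S,x)\setminus S$. Call the pair $(T,x)$ *exceptional* if, for some such $S$,
$$c_T\in\operatorname{int}S\quad\text{and}\quad\operatorname{int}T\subset K(S,x).$$
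In that case $c_T\notin T$, so $T$ is obtuse and bad. Each $T$ occurs in at most one exceptional pair, because $c_T$ determines $S$ and the three regions $K(S,\cdot)$ are disjoint.

Let $d_T(x)$ be the graph distance from $x$ to the vertex set of $T$. Let $k(T)\in\{0,1,\dots,\infty\}$ be the least value of $d_T$ at a bad vertex. Split the pairs into four classes, with total weights $W_1,\dots,W_4$:

1. $x$ is bad, or the pair is exceptional.
2. $x$ is good, $T$ is bad, and the pair is not exceptional.
3. $x$ and $T$ are good, and $d_T(x)>k(T)$.
4. $x$ and $T$ are good, and $d_T(x)\le k(T)$.

Put $Y=\sum_{T\text{ good}}a_T(u_T-1)$ and $\mathcal E=\sum_{T\text{ good}}E_T$. In §§3–4 we prove that, for some $c\ge0$,
$$W_1\le\sum_{T\text{ bad}}D_T-0.0066B,\qquad W_2\le0.0011B,\qquad W_3\le0.0033B,\tag{8}$$
$$W_4-\tau\sum_{T\text{ good}}\lambda_T\le-cY+0.45\,\mathcal E+0.0001B.\tag{9}$$

*Proof of Theorem 3 from (8) and (9).* Let $W'$ be the weight of the pairs in classes 1–3 whose triangle is good. Summing (7) over good triangles and using (9) gives
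$$(1+c)Y\le W'+0.45\,\mathcal E+0.0001B.$$
The right side is nonnegative, so it also bounds $Y$. Now add (7) for the active bad triangles, and use (4) and (8):
$$\sum_T(a_T-1)+\mathcal E+\sum_{T\text{ bad}}D_T\le\sum_{T\text{ bad}}D_T+0.45\,\mathcal E-0.0021B.$$
Thus $\sum_T(1-a_T)\ge0.55\,\mathcal E+0.002B$, which implies (3). ∎

## 3. Classes 1 and 2

Write $\operatorname{pow}(T,x)=|x-c_T|^2-u_T\ge0$ for the power of $x$ with respect to the circumcircle of $T$.

**Lemma 5.** *Let $S=xyz$ be an acute Delaunay triangle, with $|y-z|=2b$ and altitude $h$ from $x$. If $(T,x)$ is a non-exceptional pair and $\operatorname{int}T$ meets $C(S,x)$, then*
$$\operatorname{pow}(T,x)\ge\min\Bigl(h^2,\ h^2-b^2+2h\sqrt{(u_T-b^2)_+}\Bigr).$$
*In particular, $\operatorname{pow}(T,x)\ge1.5$ if $S$ is good.*

*Proof.* The boundary of $K=K(S,x)$ consists of $[y,z]$ and two rays. Suppose $\Omega_T$ meets one of the rays, say the one starting at $y$. Since $y\notin\Omega_T$, the whole chord of $\Omega_T$ on that line lies beyond $y$. Hence $\operatorname{pow}(T,x)\ge|x-y|^2\ge h^2$.

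Now suppose $\Omega_T$ misses both rays. Let $\Pi$ be the open half-plane bounded by the line $yz$ and not containing $x$. The connected sets $\operatorname{int}T$ and $\Omega_T\cap\Pi$ meet $K$ and miss $\partial K$. So both lie in $K$.

We claim that $c_T\in\overline\Pi$. Suppose not. The arc $\partial\Omega_T\cap\overline\Pi$ has its endpoints in $[y,z]\subset\overline{\Omega_S}$. It contains the three vertices of $T$, none of which lies in $\Omega_S$. Hence the distance from $c_S$ attains its maximum over the arc at an interior point $q$ of the arc. Either $c_T=c_S$, or $q$ is the point of $\partial\Omega_T$ farthest from $c_S$. In both cases $c_T\in[c_S,q)$.

Since $S$ is acute, $c_S\in C(S,x)$. Also $q\in\overline K$. By convexity of the cone, $c_T\in C(S,x)\setminus\overline\Pi=\operatorname{int}S$. The pair is then exceptional, a contradiction. This proves the claim.

It follows that $c_T\in\overline K$, so $[x,c_T]$ meets $[y,z]$ at a point $m=(1-t)y+tz$. We have $|x-m|\ge h$ and
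$$|c_T-m|^2=(1-t)|c_T-y|^2+t|c_T-z|^2-4t(1-t)b^2\ge u_T-b^2.$$
Squaring $|x-c_T|=|x-m|+|m-c_T|$ gives the stated bound.

If $S$ is good, Lemma 4 and $u_T\ge0.98$ bound the minimum below by $\min(1.37^2,\ 1+2\cdot1.37\cdot0.2)>1.5$. ∎

Distribute the weight of each non-exceptional pair $(T,x)$ among the corners at $x$. The corner $(S,x)$ receives the fraction $|T\cap C(S,x)|/|T|$. Let $\operatorname{ch}(S,x)$ be the total it receives.

**Lemma 6.** *A corner of angle $\theta$ satisfies*
$$\operatorname{ch}(S,x)\le0.269\,\theta/\pi-\bar a_S/24.\tag{10}$$
*If all contributing pairs have power at least $\kappa$, where $\kappa\ge0.02$, then*
$$\operatorname{ch}(S,x)\le0.269\,(\theta/\pi)\,(1+8\kappa/7)^{-6}.\tag{11}$$

*Proof.* For (10) take $\kappa=0$. Put $V=1+8\kappa/7$. The function $\frac13(q-\frac78V)q^{-8}$ has its maximum at $q=V$, so it has the nonincreasing majorant
$$g(q)=\begin{cases}V^{-7}/24&0\le q\le V,\\ \frac13(q-\frac78V)q^{-8}&q\ge V,\end{cases}\qquad\int_0^\infty g=\frac{V^{-6}}{18}.$$

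Consider a contributing pair, and let $q=|x-c_T|^2\ge u_T+\kappa$. Then
$$w(T,x)\le\tfrac13a_T(q-\kappa-1+\mu)_+f(\sqrt q)\le a_Tg(q).$$
For $q\ge1$ the last step uses (A1) and $\mu\le1/8$. The case $q<1$ can occur only when $\kappa=0$, and there it follows from (A2).

Every $z\in T$ satisfies $|z-x|\le\sqrt q+R_T\le2\sqrt q$. The contributing triangles have disjoint interiors and differ from $S$. Therefore
$$\operatorname{ch}(S,x)\le\frac1{A_0}\int_{C(S,x)\setminus S}g\Bigl(\frac{|z-x|^2}4\Bigr)dz=\frac{\theta V^{-6}}{9A_0}-\frac1{A_0}\int_Sg\Bigl(\frac{|z-x|^2}4\Bigr)dz.$$
Since $\pi/(9A_0)<0.269$, this proves (11).

For (10), shrink $S$ about $x$ by the factor $1/\max(1,R_S)$. The result has area $A_0\bar a_S$ and lies within distance 2 of $x$, where the integrand equals $1/24$. ∎

**The bound for $W_1$.** For a bad triangle $S$, let $\Xi(S)$ be the sum of its three corner charges, plus the weight of the exceptional pair $(S,x)$ if there is one. Write $D=D_S$. We claim that
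$$\Xi(S)\le D-0.01.\tag{12}$$
By (10) and (5), the three corner charges total at most $0.144+D/8$. There are three cases.

*Case 1: $S$ is not acute.* Then $D>0.23$. If $(S,x)$ is exceptional, then $u=u_S>1$, and its weight is at most
$$\tfrac13p_S\,(u-\tfrac78)u^{-7}\le\tfrac{0.77}3\cdot\tfrac7{48}<0.038,$$
because $(u-\frac78)u^{-7}$ is largest at $u=49/48$. So $\Xi(S)\le0.182+D/8\le D-0.01$.

*Case 2: $S$ is acute and $D\ge0.18$.* Then $\Xi(S)\le0.144+D/8\le D-0.01$.

*Case 3: $S$ is acute and $0.02<D<0.18$.* Put $t=1.299(1-D)$. By (5) and Lemmas 4(a) and 5, we may use $\kappa=2t(t-1)>0.13$ in (11). Thus
$$\Xi(S)\le0.269\,V^{-6},\qquad V=1+\tfrac{16}7t(t-1).$$
On this interval $7V'(t)^2>V(t)V''(t)$, so $V^{-6}$ is convex in $D$. It suffices to check (12) at the endpoints. At $D=0.02$ we have $V>1.79$ and $0.269V^{-6}<0.01$. At $D=0.18$ we have $V>1.15$ and $0.269V^{-6}<0.17$. This proves (12).

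The remaining weight in class 1 goes to corners of good triangles at bad vertices. There are at most $3B$ bad vertices, so these corners have total angle at most $6\pi B-\pi B=5\pi B$. By Lemma 5 and (11) with $\kappa=1.5$, they receive at most
$$5\cdot0.269\cdot(7/19)^6B\le0.0034B.$$
Together with (12), this gives the bound for $W_1$ in (8).

**The bound for $W_2$.** Fix an active bad triangle $T$, and put $q=u_T+1.5>1.57^2$. If $(T,x)$ is in class 2, all triangles at $x$ are good. So Lemma 5 gives $|x-c_T|^2\ge q$. Also $\lambda_T\le\frac13q(q-\frac{19}8)$. By (6), these pairs have total weight at most
$$\tfrac{3.71}3\,(q-\tfrac{19}8)\,q^{-6}\le\tfrac{3.71}3\cdot0.475\cdot2.85^{-6}<0.0011,$$
since the maximum occurs at $q=2.85$. Summing over $T$ gives $W_2\le0.0011B$.

## 4. Classes 3 and 4

Put $t_m=0.36+1.37m$. We will use three numerical bounds:
$$\begin{gathered}\sum_{m\ge1}(2m-1)t_m^{-14}<0.00047,\qquad\sum_{m\ge1}(6m+3)m^4t_m^{-18}<0.00047,\\ \sum_{m\ge1}(6m+3)m^3\Bigl(\frac{3m+1}2\Bigr)^{-17}<0.00007.\end{gathered}\tag{13}$$
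To check them, note that $1.73^{14}>2150$ and $1.73^{18}>19260$. In each series the terms with $m\ge2$ total less than $10^{-6}$.

**Lemma 7.** *Let $(T,x)$ be a pair with $T$ and $x$ good, and let $m=\min(d_T(x),k(T)+1)$. Then $|x-c_T|\ge t_m$.*

*Proof.* Let $\varphi$ be the piecewise affine interpolation of $\min(d_T,m-1)$. It is constant on each bad triangle. On a good triangle its vertex values are integers differing by at most one. So its gradient there is zero or has length equal to the reciprocal of an altitude. Hence $\varphi$ is $(1/1.37)$-Lipschitz.

Now $\varphi=0$ on $T$, which contains the disc of radius $0.36$ about $c_T$. Also $\varphi=m-1$ on the star of $x$, which contains the disc of radius $1.37$ about $x$. These discs have disjoint interiors and are at distance at least $1.37(m-1)$. ∎

### 4.1 Charts

The *level* of $v\in H$ is its graph distance to the vertices of the central tile. Let $G_j$ be the union of the tiles whose vertices all have level at most $j$. In barycentric coordinates with respect to the central tile,
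$$G_j=\{-j\le\beta_1,\beta_2,\beta_3\le j+1\}.$$
Thus $G_j$ is convex, and $G_{j+1}$ is the union of the tiles meeting $G_j$. There are $6m+3$ vertices of level $m$. For $m\ge1$ they satisfy $t_m\le(3m+1)/2\le|v|\le3m$.

A *dart* is a directed edge, and it belongs to the triangle on its left. Fix a dart $e_0$ of the central tile.

**Lemma 8.** *Let $e$ be a dart of a good triangle $T$, and let $j\le k(T)$ be an integer. There is a unique continuous map $\Phi_e:G_j\to\mathbb R^2$ that takes $e_0$ to $e$ and maps each tile affinely onto a Delaunay triangle, preserving orientation. All image triangles are good, and the vertices of $G_j$ are mapped onto $\{x:d_T(x)\le j\}$.*

*Proof.* The map on one tile determines the map on each adjacent tile, which gives uniqueness. For existence, suppose $\Phi_e$ is defined on $G_j$ with $j<k(T)$.

Each vertex $v$ of $G_j$ is mapped to a good vertex, which has degree six. By convexity, the tiles of $G_j$ at $v$ are consecutive. So the map on those tiles extends uniquely to an isomorphism from the star of $v$ to the star of $\Phi_e(v)$.

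For adjacent vertices $v,v'$ of $G_j$, the two extensions agree on the edge $vv'$, and hence on both tiles containing it. This defines the map on every tile of $G_{j+1}$. Every interior edge of $G_{j+1}$ has an endpoint in $G_j$, so the maps agree across edges. Since $G_{j+1}$ is convex, the extension is continuous. The remaining assertions follow because stars are mapped onto stars of good vertices. ∎

We will not need $\Phi_e$ to be injective.

Consider two operations on darts: reversal, and passing to the next dart of the same triangle. Both permute the $6N$ Delaunay darts modulo $\Gamma$. For each dart $\eta$ of the reference tiling, fix a word in these operations that leads from $e_0$ to $\eta$. Choose it to stay within the smallest $G_j$ containing the tile of $\eta$. The same word defines a **permutation** $L_\eta$ of all Delaunay darts modulo $\Gamma$, whatever defects are present. It satisfies
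$$\Phi_e(\eta)=L_\eta(e)\quad\text{whenever the tile of }\eta\text{ lies in some }G_j\text{ with }j\le k(T).\tag{14}$$

### 4.2 The bound for $W_3$

Fix a finite $k$. For each vertex $v$ of level $k$, choose a dart $\eta(v)$ with tail $v$ that belongs to a tile of $G_k$.

Suppose $e$ is a dart of a good triangle with $k(T)=k$. By Lemma 8, some $\Phi_e(v)$ with $v$ of level $k$ is bad. Then $L_{\eta(v)}(e)$ is a dart of a good triangle with a bad tail. There are at most $6\cdot3B$ such darts. Since each $L_\eta$ is injective, the number of good triangles with $k(T)=k$ is at most
$$\tfrac13(6k+3)\cdot18B=18(2k+1)B.$$
By Lemma 7, (6) and (13),
$$W_3\le0.103\cdot3.71\cdot18B\sum_{k\ge0}(2k+1)t_{k+1}^{-14}\le0.0033B.$$
This completes the proof of (8).

### 4.3 The bound for $W_4$

For functions on darts, write $\langle\phi\rangle=\frac13\sum_e\phi(e)$ and $\|\phi\|^2=\langle\phi^2\rangle$. Both are unchanged when $\phi$ is composed with a permutation $L_\eta$. Put
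$$Z=\sum_{T\text{ good}}\varepsilon_T^2=\mathcal E/0.96.$$

For a dart $e$ of a good triangle $T$, let $\delta(e)+\pi/3$ be the angle of $T$ at the tail of $e$. Also set
$$\xi(e)=|e|/\sqrt3-1,\qquad\xi_0(e)=R_T-1,\qquad\lambda(e)=\lambda_T.$$
Set all four functions equal to zero on darts of bad triangles. Then
$$\|\delta\|,\|\xi\|,\|\xi_0\|\le\sqrt Z,\qquad\langle\delta\rangle=0,\qquad|\langle\xi-\xi_0\rangle|\le Z,\qquad|\langle\xi_0\rangle-Y/2|\le Z.\tag{15}$$

The first statement follows from Lemma 4, and the second from the angle sum. For the third, the three numbers $|e|/\sqrt3$ in $T$ have product $p_TR_T^3$ and mean at most $R_T$. So their mean differs from $R_T$ by at most $R_T(1-p_T^{1/3})\le E_T$. For the fourth, use
$$R_T-1-\tfrac12a_T(u_T-1)=-\tfrac12(R_T-1)^2-\tfrac12(a_T-1)(u_T-1),$$
together with $|R_T-1|\le0.51\varepsilon_T$ and $|a_T-1|\le\varepsilon_T+E_T\le1.14\varepsilon_T$.

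Let $\lambda_0=\mu/3\le1/24$. On good triangles,
$$|\lambda_T-\lambda_0|\le\tfrac13\bigl(a_T|u_T-1|+\mu|a_T-1|\bigr)\le\varepsilon_T/2.$$
Hence
$$\|\lambda-\lambda_0\|^2\le Z/4+B/576.\tag{16}$$

**Step 1: distances along paths.** Identify $\mathbb R^2$ with $\mathbb C$. For $v\in H$ of level $m\ge1$, fix a shortest edge path $v_0,\dots,v_m=v$ from the central tile. Put $z_0=v_0$ and $z_j=v_j-v_{j-1}$. Thus $|z_0|=1$, $|z_j|=\sqrt3$ for $j\ge1$, and $\sum z_j=v$.

Let $e$ belong to a good triangle $T$ with $k(T)\ge m$. Compare the polygonal line $c_T,\Phi_e(v_0),\dots,\Phi_e(v_m)$ with $0,v_0,\dots,v_m$. By (14), its segments have lengths $|z_j|(1+\xi_j(e))$. Here, for $j\ge1$, $\xi_j=\xi\circ L_\eta$ with $\eta$ the dart from $v_{j-1}$ to $v_j$.

Each turning angle differs from the reference angle by a signed sum of at most three terms $\delta(L_\eta e)$. The darts $\eta$ and the signs depend only on the path. Indeed, two edges at a vertex of degree six are separated by at most three triangles. At $\Phi_e(v_0)$, the angle between the radius and a side of $T$ is $\pi/2$ minus an angle of $T$. At most two further triangles separate the appropriate side from the next edge.

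Consequently
$$|\Phi_e(v)-c_T|=\Bigl|\sum_{j=0}^mz_j(1+\xi_j(e))\exp(i\Theta_j(e))\Bigr|,$$
where $\Theta_j$ is a fixed signed sum of at most $3j$ functions $\delta\circ L_\eta$.

The functions $\xi_j$ and $\Theta_j$ are defined on *all* darts. So is
$$\Delta_v=\operatorname{Re}\Bigl[\frac{\bar v}{|v|}\sum_{j=0}^mz_j\bigl((1+\xi_j)\exp(i\Theta_j)-1\bigr)\Bigr].$$
For $T$ good with $k(T)\ge m$, we obtain
$$|\Phi_e(v)-c_T|\ge|v|+\Delta_v(e).\tag{17}$$

**Step 2: averaging.** By (15), $\|\Theta_j\|\le3j\sqrt Z$ and $\langle\Theta_j\rangle=0$. Since $|(1+\xi)\exp(i\Theta)-1|\le|\xi|+|\Theta|$,
$$\|\Delta_v\|\le\Bigl(1+\sqrt3\sum_{j=1}^m(1+3j)\Bigr)\sqrt Z\le8m^2\sqrt Z.\tag{18}$$
Since $|(1+\xi)\exp(i\Theta)-1-\xi-i\Theta|\le|\xi\Theta|+\Theta^2/2$, (15) also gives
$$\langle\Delta_v\rangle\ge\frac{|v|}2Y-\Bigl(|v|+\sqrt3m+\sqrt3\sum_{j=1}^m\bigl(3j+\tfrac92j^2\bigr)\Bigr)Z\ge\frac{|v|}2Y-18m^3Z.$$
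By (16) and (18),
$$|\langle(\lambda-\lambda_0)\Delta_v\rangle|\le8m^2\bigl(\|\lambda-\lambda_0\|^2+Z/4\bigr)\le m^2(4Z+B/72).$$
Therefore
$$\langle\lambda\Delta_v\rangle\ge\tfrac12\lambda_0|v|Y-m^3(5Z+B/72).\tag{19}$$

**Step 3: a quadratic majorant.** For $v$ of level $m\ge1$, put
$$F_v(\Delta)=f(|v|)+f'(|v|)\Delta+136\,t_m^{-18}\Delta^2.$$
We claim that
$$f(r)\le F_v(\Delta)\quad\text{whenever}\quad r\ge\max(t_m,|v|+\Delta).\tag{20}$$
Let $\Delta'=\max(\Delta,t_m-|v|)$. By monotonicity, Taylor's theorem and (A3), we have $f(r)\le f(|v|+\Delta')\le F_v(\Delta')$. Also $F_v(\Delta')\le F_v(\Delta)$, because $t_m\le|v|$ and $F_v$ decreases on $(-\infty,0]$. This proves (20). Taking $r$ large shows that $F_v\ge0$ everywhere.

Let $e$ be a dart of a good triangle $T$. By Lemma 8, each $x$ with $(T,x)$ in class 4 equals $\Phi_e(v)$ for some $v$ of level $d_T(x)$. Distinct points $x$ give distinct $v$. Lemma 7, (17), (20) and the nonnegativity of $F_v$ now give
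$$\sum_{x:\,(T,x)\text{ in class }4}f(|x-c_T|)\le\sum_vF_v(\Delta_v(e)).$$
Here and below $v$ ranges over all vertices of level $m=m(v)\ge1$, so $\sum_vf(|v|)=\tau$.

Multiply by $\lambda_T/3$ and sum over the darts of good triangles. Since $f'\le0$, (18) and (19) yield
$$W_4-\tau\sum_{T\text{ good}}\lambda_T\le-cY+\Bigl(5Z+\frac B{72}\Bigr)\sum_vm^3|f'(|v|)|+0.103\cdot136\cdot64\,Z\sum_vm^4t_m^{-18},$$
where $c=\frac12\lambda_0\sum_v|v||f'(|v|)|\ge0$.

By (A3) and (13), $\sum_vm^3|f'(|v|)|<0.0012$, and the last term is at most $0.422Z$. So the right side is at most $-cY+0.43Z+0.0001B$. As $0.43/0.96<0.45$, this proves (9) and completes the proof of Theorem 3. ∎

## 5. Proofs of Theorems 1 and 2

Baernstein [2] proved that every Gaussian potential of the hexagonal lattice attains its minimum at the centers of the triangles. The same holds for $r^{-s}$ with $s>2$, which is a positive mixture of Gaussians.

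The lattice $\Lambda$ and its two cosets of triangle centers together form a lattice congruent to $\Lambda/\sqrt3$. So for $f=r^{-s}$ we have $3^{s/2}\zeta_\Lambda(s)=\zeta_\Lambda(s)+2P_f(\Lambda)$, that is,
$$P_f(\Lambda)=\tfrac12(3^{s/2}-1)\zeta_\Lambda(s).\tag{21}$$

### Proof of Theorem 1

For $1\le\rho\le1.05$, let $\Lambda_\rho=\rho^{-1/2}\Lambda$. Its triangles have circumradius $r_\rho=(2A_0\rho)^{-1/2}$. The rescaled kernel $f(r_\rho r)/f(r_\rho)$ is admissible. In the Gaussian case this holds because $\beta=\pi\alpha/(2A_0\rho)>8$.

*Claim.* A periodic multiset $X$ with $P_f(X)\ge P_f(\Lambda_\rho)$ has density at least $\rho$, with equality only if $X$ is congruent to $\Lambda_\rho$.

Rescale so that $r_\rho=1$. If $X$ has no repeated points, the density bound follows from (3). Equality forces $E_T=0$ for all $T$, so the triangulation is the equilateral tiling.

Suppose $X$ has a repeated point. Contract $X$ by a factor close to 1, which strictly increases the minimum of the potential. That minimum is lower semicontinuous in the positions of the points. So a small periodic perturbation gives a set to which Theorem 3 applies and which has a Delaunay edge shorter than 1.

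A triangle with $E_T\le0.02$ has $p_T\ge0.98$ and $u_T\ge6/7$. By Lemma 4 applied to $T/R_T$, its sides exceed $1.57\sqrt{6/7}>1$. Hence the right side of (3) is at least $0.002$. Letting the contraction factor tend to 1 shows that the density of $X$ is strictly greater than $\rho$. This proves the claim, and with $\rho=1$ it gives the equality statement of the theorem.

Now let $X$ be any multiset as in the theorem, and suppose $P_f(X)>P_f(\Lambda)$. By continuity, $P_f(X)>P_f(\Lambda_\rho)$ for some $\rho\in(1,1.05]$. Put $L'=L-\sqrt L$.

We have $\#(X\cap Q_L)=O(L^2)$ and $f(r)=O(r^{-16})$. So the points outside $Q_L$ contribute $o(1)$ to $U_X$, uniformly on $Q_{L'}$. For large $L$, the periodic multiset $(X\cap Q_L)+L'\mathbb Z^2$ therefore has polarization at least $P_f(\Lambda_\rho)$. Its density is at most $1+o(1)$, which contradicts the claim. ∎

### Proof of Theorem 2

**(a)** Let $f=r^{-s}$. Periodizing an $N$-point configuration by $\mathbb Z^2$ gives a multiset of density $N$. By Theorem 1 and scaling,
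$$\mathcal P_s([0,1]^2,N)\le N^{s/2}P_f(\Lambda)\qquad\text{for every }N.$$

Conversely, the $(1+o(1))L^2$ points of $\Lambda\cap Q_{L+\sqrt L}$ have potential at least $P_f(\Lambda)-o(1)$ on $Q_L$. Moving each of them to its nearest point in $Q_L$ does not decrease the potential there. Hence $\sigma_{s,2}=P_f(\Lambda)$, and (21) gives (2).

**(b)** Fix a small $\gamma>0$. By Vitali's covering theorem, all but a fraction $\gamma$ of the area of $A$ is covered by finitely many disjoint pieces of the following kind. Each piece is the graph of a $\gamma$-Lipschitz $C^1$ map over a closed square in a tangent plane.

Fix a piece, with square $Q$ centered at the origin. By equidistribution [4], for large $N$ the piece contains
$$N'=(1+O(\gamma))\,N|Q|/\mathcal H_2(A)$$
points of $\omega_N$. The points outside the piece contribute only $O(N)=o(N^{s/2})$ to the potential on the graph over $Q'=(1-\gamma)Q$.

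Orthogonal projection does not increase distances. By (1), the projections of the $N'$ points therefore have potential at least
$$(1-o(1))\,\sigma_{s,2}\,(N/\mathcal H_2(A))^{s/2}\quad\text{on }Q'.$$
By (a), this is asymptotic to the polarization of the hexagonal lattice of side $\ell_N$.

Periodize the projected points with period cell $Q'$, and dilate by $(1-\gamma)\sqrt3/\ell_N$. For large $N$, the minimum of the resulting potential exceeds $U_H(0)$. After an arbitrarily small perturbation to separate repeated points, Theorem 3 applies. The left side of (3) is $O(\gamma)N'$.

Thus all but $O(\sqrt\gamma)N'$ triangles have $E_T\le\sqrt\gamma$. By Lemma 4, all but $O(\sqrt\gamma)N'$ points have a star consisting of six triangles with sides $\sqrt3+O(\gamma^{1/4})$.

Discard also the $O(\gamma)N'$ points that project outside $(1-3\gamma)Q$. For large $N$, each remaining point has its six neighbors in the same periodic copy, and is farther than $\ell_N$ from the part of $A$ outside the piece. Lifting back to $A$ changes difference vectors by a relative error of at most $\gamma$. So the remaining points have both required properties, provided $\gamma$ is small in terms of $\epsilon$.

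Summing over the pieces, at most $O(\sqrt\gamma)N$ points fail for large $N$. Letting $\gamma\to0$ completes the proof. ∎
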